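\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Schw}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fL}{\mathfrak{L}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\numberwithin{equation}{section}

\title{Finite multiplicities, zeta integrals and local functional equations\\
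on $p$-adic spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
W.-W.~Li has attached local zeta integrals to affine spherical embeddings. Over a
$p$-adic field, their convergence was known when the open orbit is symmetric, or
wavefront under a split group. The functional equation for prehomogeneous vector
spaces required a further hypothesis on the boundary. We remove all these
conditions. The main step is a proof of the finite multiplicity conjecture: a
homogeneous space of a reductive group over a $p$-adic field has finite
multiplicities if and only if a minimal parabolic subgroup has an open orbit on it.
Arbitrary finite-dimensional twists are allowed. We also show that the resulting
$\gamma$-factors describe the Fourier transform in the Plancherel decomposition.
\end{abstract}

\section{Introduction}

A theory of local zeta integrals rests on three properties: convergence,
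continuation in the complex parameter, and a functional equation. When the integrand
involves coefficients of a representation on a homogeneous space, one must also know
that the representation has only finitely many independent realizations there. The
purpose of this article is to prove these four properties in the $p$-adic,
prehomogeneous setting of \cite{Li1}, assuming only sphericity. Finiteness and
convergence will be obtained well beyond that setting.

Throughout, $F$ is a finite extension of $\mathbb{Q}_p$ with residue field of order
$q$, and $G$ is a connected reductive $F$-group with a minimal parabolic
$F$-subgroup $P$. An algebraic subgroup $H \subset G$, or the space
$H \backslash G$, is called \emph{$F$-spherical} if $P$ has an open orbit on
$H \backslash G$. Spherical subgroups in the usual, absolute sense are
$F$-spherical. The two notions coincide when $G$ is split.

\subsection{Review of prior works}

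\paragraph{Zeta integrals.}
Let $X$ be an affine $G$-variety with an open orbit $X^+ \simeq H \backslash G$.
Suppose that $\partial X := X \smallsetminus X^+$ is the zero locus of
$f_1 \cdots f_r$, where $f_i$ is a relative invariant with eigencharacter
$\omega_i$. For $\lambda \in \CC^r$ put $|f|^\lambda := \prod_i |f_i|^{\lambda_i}$,
and define $|\omega|^\lambda$ likewise. As in \cite{Li1}, the spaces
$C^\infty(X^+)$, $C^\infty_c(X^+)$ and $L^2(X^+)$ consist of half-densities on
$X^+(F)$. For an irreducible smooth representation $\pi$ of $G(F)$, set
\[
  \mathcal{N}_\pi := \Hom_{G(F)}(\pi, C^\infty(X^+)), \qquad
  Z_{\lambda,\varphi}(v \otimes \xi) := \int_{X^+(F)} \varphi(v)\, |f|^\lambda\, \xi .
\]
Here $\varphi \in \mathcal{N}_\pi$, $v \in \pi$, and $\xi$ lies in a Schwartz space.
Its elements are square-integrable, with support relatively compact in $X(F)$. When
$X$ is a vector space, one takes the space $\Schw(X)$ of Schwartz--Bruhat
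half-densities.

For $G$ split and $X^+$ wavefront, Li proved convergence for $\Re\lambda_i \gg 0$
\cite[\S5.3]{Li1}, and rationality in the prehomogeneous case \cite[\S6.2]{Li1}. His
functional equation \cite[\S6.3]{Li1} needs an additional hypothesis: each boundary
stabilizer must lie between a parabolic subgroup and its unipotent radical, subject
to a condition on central characters. The later account \cite{Li3} allows symmetric
spaces under non-split groups and certain bundles over these spaces, but retains the
boundary hypothesis. For a class of symmetric spaces and their minimal principal
series, see Harinck--Rubenthaler \cite{HR}. Over $\mathbb{R}$, absolute sphericity
suffices \cite{Li2}; the proof uses invariant differential operators.

\paragraph{Multiplicities.}
Over $\mathbb{R}$, Kobayashi and Oshima \cite{KO} characterized finite
multiplicities by the existence of an open $P$-orbit. Over $F$, finiteness is due to
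Delorme \cite{De} for symmetric spaces and mixed models, and to
Sakellaridis--Venkatesh \cite[Theorem 5.1.5]{SV} for wavefront spaces under split
groups. It is conjectured for all $F$-spherical pairs, twisted by any character; see
\cite[\S\S1,\,3]{AS}. In \cite[\S4.1]{Li1} it is imposed as an axiom.

\subsection{Positive results}

\begin{maintheorem}\label{thm:A}
For an algebraic subgroup $H \subset G$, the following are equivalent.
\begin{enumerate}
\item[(i)] $H$ is $F$-spherical.
\item[(ii)] $\dim \Hom_{H(F)}(\pi, \eta) < \infty$ for every smooth representation
  $\pi$ of $G(F)$ of finite length and every finite-dimensional smooth
  representation $\eta$ of $H(F)$.
\item[(iii)] $\dim \Hom_{H(F)}(\pi, \CC) < \infty$ for every irreducible smooth $\pi$.
\end{enumerate}
\end{maintheorem}

By Frobenius reciprocity, the finiteness axiom of \cite{Li1} therefore always holds.
The results of \cite[\S3]{AS} on finite generation over Hecke algebras and on
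finiteness of Ext groups also become unconditional in characteristic zero.

\begin{maintheorem}\label{thm:B}
Let $X^+ \hookrightarrow X$ be as above with $X^+$ $F$-spherical, and let $\pi$ be
irreducible. There exists $\kappa \in \mathbb{R}$ with the following property. If
$\Re\lambda_i \geq \kappa$ for all $i$, then $|f|^\lambda \varphi(v)$ is
square-integrable on $C \cap X^+(F)$ for all $\varphi \in \mathcal{N}_\pi$,
$v \in \pi$ and compact $C \subset X(F)$. In particular, the zeta integrals converge
absolutely in this range.
\end{maintheorem}

Now let $X$ be a linear representation of $G$ with an affine open orbit $X^+$, and
let $f_1, \ldots, f_r$ be the irreducible equations over $F$ of the hypersurface
$\partial X$. The dual $\check{X}$ is then prehomogeneous. Its open orbit is
$G$-isomorphic to $X^+$, and its basic relative invariants $\check{f}_i$ have
eigencharacters $\omega_i^{-1}$; see \cite[Chapter 2]{Ki} and
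\cite[Proposition 2.2]{Li3}. Define $\check{\mathcal{N}}_\pi$ and $\check{Z}_\lambda$
for $\check{X}$, using the twist $\prod_i |\check{f}_i|^{-\lambda_i}$. The Fourier
transform of half-densities is a $G(F)$-equivariant isomorphism
$\mathcal{F}: \Schw(X) \to \Schw(\check{X})$ by \cite[\S6.1]{Li1}. Put
\[
  z_i := q^{-\lambda_i}, \qquad
  \mathcal{O} := \CC[z_1^{\pm 1}, \ldots, z_r^{\pm 1}], \qquad
  \mathcal{K} := \operatorname{Frac}(\mathcal{O}).
\]
Let $\mathcal{L}_\pi$ be the $\mathcal{K}$-vector space of bilinear maps
$B: \pi \times \Schw(X) \to \mathcal{K}$ whose values have a common denominator and
which satisfy $B(\pi(g)v, g\xi) = |\omega|^{-\lambda}(g) B(v, \xi)$.

\begin{maintheorem}\label{thm:C}
Let $X$ be a prehomogeneous vector space whose open orbit is affine and
$F$-spherical. Let $\pi$ be irreducible.
\begin{enumerate}
\item[(i)] There are polynomials $t_i \in \CC[z_i]$ with $t_i(0) = 1$ such that
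  $t_1 \cdots t_r \, Z_{\lambda,\varphi}(v \otimes \xi) \in \mathcal{O}$ for all
  $\varphi$, $v$ and $\xi$.
\item[(ii)] The zeta integrals induce an isomorphism
  $\mathcal{N}_\pi \otimes \mathcal{K} \to \mathcal{L}_\pi$.
\item[(iii)] There is a unique $\mathcal{K}$-linear map
  $\gamma(\pi): \check{\mathcal{N}}_\pi \otimes \mathcal{K} \to
  \mathcal{N}_\pi \otimes \mathcal{K}$ such that
  \[
    \check{Z}_{\lambda,\check{\varphi}}(v \otimes \mathcal{F}\xi)
    = Z_{\lambda,\gamma(\pi)\check{\varphi}}(v \otimes \xi)
  \]
  for all $\check{\varphi}$, $v$ and $\xi$. It is an isomorphism.
\end{enumerate}
\end{maintheorem}

In Theorem \ref{thm:L2} we also prove, for these spaces, the hypothesis of
\cite[\S4.6]{Li1} that relates $\gamma(\pi)$ to the Plancherel decomposition. A
split example outside the wavefront class is $X = V \oplus V$ under
$\mathrm{Sp}(V) \times \Gm^2$, with $\dim V \geq 4$. We do not compute the
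$\gamma$-factors, and we do not bound multiplicities uniformly in $\pi$.

Let us indicate the idea behind Theorem \ref{thm:A}. One has to show that
supercuspidal representations do not occur in the degenerations of $H \backslash G$
at infinity. In the wavefront case these degenerations are parabolically induced. In
general they are not, and we use instead an invariant-theoretic property of their
cotangent bundles (Proposition \ref{prop:vector}). It produces a function on $G(F)$
that can be decreased indefinitely on the support of a coefficient. This is
impossible for a supercuspidal representation (Proposition \ref{prop:vanishing}).

\subsection{Structure of this article}

In \S\ref{sec:geom} we study limits of conjugates of $\fh$. In \S\ref{sec:analytic}
we record two lemmas on smooth representations. Theorems \ref{thm:A}, \ref{thm:B}
and \ref{thm:C} are proved in \S\ref{sec:finite}, \S\ref{sec:conv} and
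\S\ref{sec:pvs}, respectively.

\subsection{Conventions}

Let $\fo \subset F$ be the ring of integers and $\varpi$ a uniformizer. The
auxiliary character $\psi$ of $F$ is trivial on $\fo$ and nontrivial on
$\varpi^{-1}\fo$. Varieties, groups and modules are defined over $F$; modules and
Lie algebras are identified with their $F$-points. Groups act on the right of
varieties, and on the left of functions and modules. We write $g\zeta$ and $g\theta$
for the actions of $G$ on $\zeta \in \fg$ and $\theta \in \fg^\vee$. ``Bounded''
means relatively compact. Fix a maximal split torus $A \subset P$ and write $P = MU$
with $M = Z_G(A)$, so that $M(F)/A(F)$ is compact. For smooth representations we
refer to \cite{Re}.

A vector in a module is \emph{unstable} if all homogeneous invariant polynomials of
positive degree vanish on it. The $G$-unstable elements of $\fg^\vee$ are called
\emph{nilpotent}. We use the following known results.
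\begin{enumerate}
\item[(K)] An unstable vector for a connected reductive group is contracted to $0$
  by a cocharacter defined over $F$ \cite[Corollary 4.3]{Ke}.
\item[(BS)] The $F$-points of a homogeneous space of a linear algebraic group $G'$
  form finitely many $G'(F)$-orbits, all open \cite{BS}.
\item[(O)] If $H$ is $F$-spherical, then $H(F) \backslash G(F) / P(F)$ is finite.
\end{enumerate}
For absolutely spherical $H$, (O) follows from (BS) and the theorem of Brion and
Vinberg \cite{Br,Vi}. In general, Knop and Zhgoon \cite{KZ} prove that only finitely
many $P$-orbits on an $F$-spherical variety have $F$-points, and (BS) again gives
(O). The reference \cite{KZ} is not needed for any of our results in the absolutely
spherical case. Nor is it needed for Theorem \ref{thm:A} (ii) when $F$-sphericity is
defined by finiteness of orbits, as in \cite{AS}.

\section{Geometric background}\label{sec:geom}

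\subsection{Eigenfunctions}

The following use of Kempf's theorem is taken from Knop--Kr\"otz \cite[\S3]{KK}.

\begin{lemma}\label{lem:eigen}
Let $Y$ be a $P$-variety with $Y(F)$ Zariski dense. Let $E \subset F[Y]^U$ be a
nonzero finite-dimensional $M$-submodule on which $A$ acts by a single weight $\mu$.
Then some homogeneous polynomial of degree $d > 0$ in the elements of $E$ is a
nonzero $P$-eigenfunction, of $A$-weight $d\mu$.
\end{lemma}
\begin{proof}
Write $M = AM^1$ with $M^1$ connected and anisotropic. Choose $y \in Y(F)$ such that
the evaluation $\mathrm{ev}_y \in E^\vee$ is nonzero. By (K), it is not
$M^1$-unstable. Hence some element of $(\operatorname{Sym}^d E)^{M^1}$ with $d > 0$
is nonzero at $y$.
\end{proof}

\subsection{Limits at infinity}

We need a Cartan decomposition, together with control of the limiting subalgebras.
The decomposition is known \cite{SV,KK}, and Step 1 below is the Local Structure
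Theorem in the form of \cite{Kn94,KK}. We give a direct proof of the precise
statement to be used.

\begin{proposition}\label{prop:limit}
Let $H$ be $F$-spherical and let $(g_n)$ be a sequence in $G(F)$. After passing to a
subsequence, we have $g_n \in H(F) w a_n c_n$ with $w \in G(F)$, $a_n \in A(F)$ and
$(c_n)$ convergent in $G(F)$, and the following holds. Put $\fh' := w^{-1}\fh$. Then
$\fh_n := a_n^{-1}\fh'$ converges in the Grassmannian to a subalgebra $\fh_\infty$
with
\[
  \fh_\infty + \fp = \fg, \qquad \fh_\infty \cap \fp = \fh' \cap \fp .
\]
\end{proposition}
\begin{proof}
It is enough to obtain the decomposition with $(c_n)$ bounded, such that
\begin{enumerate}
\item[(a)] $\fh' \cap \fp$ is $A$-stable;
\item[(b)] each $\zeta \in \fg$ is congruent modulo $\fh_n$ to an element of $\fp$
  that remains bounded as $n \to \infty$.
\end{enumerate}
Indeed, $c_n$ and $\fh_n$ converge along a subsequence, and (b) gives
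$\fh_\infty + \fp = \fg$. By (a), $\fh_\infty \cap \fp$ contains
$\fh' \cap \fp = \fh_n \cap \fp$. Both have dimension $\dim \fh - \dim \fg/\fp$.

By Chevalley's theorem, $H$ is the stabilizer of a line in a module. The
$G \times \Gm$-orbit of a generator of this line is quasi-affine and $F$-spherical,
and its stabilizer projects isomorphically onto $H$. The decomposition and the
properties (a), (b) descend along $G \times \Gm \to G$. We may therefore assume that
$Y := H \backslash G$ is quasi-affine. Put $R := F[Y]$, and let $\mathring{Y}$ be
the open $P$-orbit.

\emph{Step 1: local structure.}
The $A$-weights of $R^U$ are dominant. Choose a nonzero $P$-eigenfunction $f \in R$
for which the set $\Theta$ of simple roots orthogonal to its weight is minimal. By
Lemma \ref{lem:eigen} and multiplication of eigenfunctions, every weight of $R^U$ is
orthogonal to $\Theta$. Let $Q = LU_Q$ be the standard parabolic subgroup attached
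to $\Theta$. Let $L_0$ be the normal subgroup of $L$ generated by its root groups
relative to $A$, so that $L = ML_0$.

Let $\phi \in R^U$ have weight $\mu$, and let $\alpha$ be a positive root of $L$.
Then $\mu + \alpha$ is not a weight of the $G$-module generated by $\phi$, so
neither is $s_\alpha(\mu + \alpha) = \mu - \alpha$. Thus $L_0$ fixes $R^U$. The
$L$-module $R^{U_Q}$ is generated by its $U \cap L$-invariants, whence
$R^{U_Q} = R^U$.

In particular, $f$ is a $Q$-eigenfunction. Let $\chi \in \fg^\vee$ be the
differential of its character, extended by zero on the opposite nilradical. On
$Y_f := \{f \neq 0\}$, consider the $Q$-equivariant map
\[
  \delta: Y_f \to \chi + \mathfrak{q}^\perp, \qquad
  \delta(y)(\zeta) := (\zeta f)(y)/f(y).
\]
Since $\chi$ pairs positively with the coroots of $U_Q$, the group $U_Q$ acts simply
transitively on $\chi + \mathfrak{q}^\perp$. Hence $S := \delta^{-1}(\chi)$ is
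$L$-stable and $S \times U_Q \simeq Y_f$. As $Y$ is quasi-affine,
$F(S) = F(Y)^{U_Q}$ is the fraction field of $R^{U_Q} = R^U$. It follows that $L_0$
acts trivially on $S$, and that $\mathring{S} := S \cap \mathring{Y}$ is a single
$M$-orbit.

Choose nonzero finite-dimensional $M$-submodules $E_1 = Ff, E_2, \ldots, E_s$ of
$R^U$ that generate the field $F(S)$, where $E_j$ has a single $A$-weight $\mu_j$.
By homogeneity, $\mathring{S} \to \bigoplus_j E_j^\vee$ has injective differential
everywhere. Let $\tilde{E}_j$ be the $G$-module generated by $E_j$.

\emph{Step 2: the decomposition.}
Put $y_n := Hg_n$. We may assume that for each $j$, the lines spanned by
$\mathrm{ev}_{y_n} \in \tilde{E}_j^\vee \smallsetminus \{0\}$ converge. By Baire's
theorem there is $k \in G(F)$ such that $y_n k \in \mathring{Y}$ for all $n$, and
such that for each $j$ the limit line does not annihilate $kE_j$. For fixed norms
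and large $n$, the points $x_n = y_n k$ then satisfy
\begin{equation}\label{eqn:generic}
  \bigl\| \mathrm{ev}_{x_n}|_{\tilde{E}_j} \bigr\|
  \leq C \bigl\| \mathrm{ev}_{x_n}|_{E_j} \bigr\|, \qquad 1 \leq j \leq s,
\end{equation}
with a constant $C$. The case $j = 1$ shows that $\delta(y_n k)$ is bounded. Thus
$y_n k \in \mathring{S}(F) u_n$ with $u_n \in U_Q(F)$ bounded. By (BS) and the
compactness of $M(F)/A(F)$, a subsequence satisfies $y_n k = y_0 a_n p_n$, with
$y_0 \in \mathring{S}(F)$, $a_n \in A(F)$ and $p_n \in P(F)$ bounded.

Write $y_0 = Hw$ with $w \in G(F)$. This gives the decomposition. The stabilizer of
$y_0$ in $\fp$ is $(\fh' \cap \fm) \oplus (\fu \cap \mathfrak{l})$, which proves (a).

\emph{Step 3: the estimate.}
Up to a change of $C$, the inequalities \eqref{eqn:generic} are unaffected by bounded
translations in $P(F)$. So they hold for $x_n := y_0 a_n$, that is,
\begin{equation}\label{eqn:bound}
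  |\phi(x_n)| = O(|\mu_j(a_n)|) \qquad \text{for every } \phi \in \tilde{E}_j .
\end{equation}
Fix a complement $\fm'$ of $\fh' \cap \fm = \fh_n \cap \fm$ in $\fm$. Given
$\zeta \in \fg$, write $\zeta \equiv \zeta'_n + \zeta''_n$ modulo $\fh_n$, with
$\zeta'_n \in \fm'$ and $\zeta''_n \in \fu_Q$.

By \eqref{eqn:bound} with $j = 1$, the derivative of $\delta$ along $\zeta$ at $x_n$
is bounded. It equals $\chi \circ \operatorname{ad}(\zeta''_n)$, an injective linear
function of $\zeta''_n$. Hence $\zeta''_n$ is bounded. For $\phi \in E_j$ we have
\[
  (\zeta\phi)(x_n) = (\zeta'_n \phi)(x_n) = \mu_j(a_n)\,(\zeta'_n \phi)(y_0).
\]
By \eqref{eqn:bound}, all the $(\zeta'_n\phi)(y_0)$ are bounded. By the choice of
the $E_j$, so is $\zeta'_n$. This proves (b).
\end{proof}

\subsection{Vanishing of invariants}\label{sec:invariants}

Consider a subalgebra $\fs \subset \fg$ and a cocharacter $\nu: \Gm \to A$ such that
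\begin{equation}\label{eqn:degenerate}
  \fs + \fp = \fg, \qquad \nu \text{ normalizes } \fs, \qquad d\nu(1) \notin \fs .
\end{equation}
Let $\fs = \bigoplus_i \fs_i$ be the grading defined by $\nu$. Let
$\fn \subset \fs$ be the subalgebra generated by the $\fs_i$ with $i \neq 0$. It is
normalized by $\fs_0$ and $\nu$, and $\fs = \fn + \fs_0$. The elements of $\fs_i$
are nilpotent for $i \neq 0$. Therefore $\fn$ is the Lie algebra of a connected
algebraic subgroup $N$ generated by unipotent subgroups. This group need not be
unipotent, but it has no nontrivial characters. Hence $N(F)$ is unimodular and
$N \backslash G$ is quasi-affine.

The next result is in the spirit of Knop's description of generic stabilizers on
cotangent bundles \cite{Kn90}.

\begin{proposition}\label{prop:vector}
There exist a finite-dimensional $G$-module $V$ and a nonzero $N$-fixed vector
$v_0 \in V$ with the following property: every $G$-invariant polynomial on
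$V \oplus \fg^\vee$ that vanishes on $\{0\} \times \fg^\vee$ also vanishes on
$\{v_0\} \times \fn^\perp$.
\end{proposition}
\begin{proof}
Let $G$ act on $F[G]$ by left translation. The algebra $R := F[G]^N$ has a grading
$\bigoplus_i R_i$ defined by $\nu$, and each $R_i$ is stable under right
translations. Since $N \backslash G$ is quasi-affine,
\begin{equation}\label{eqn:differentials}
  \{ d\phi_1 : \phi \in R, \ \phi(1) = 0 \} = \fn^\perp .
\end{equation}
As $d\nu(1) \notin \fn$, there is a nonzero $v_0 \in R_j$ for some $j \neq 0$. Let
$V$ be the span of its left translates.

Suppose that $\phi \in R_i$ is nonzero, right $U$-invariant, and of weight $\mu$
under right translation by $A$. We claim that
\begin{equation}\label{eqn:weights}
  i = -\langle \mu, \nu \rangle .
\end{equation}
Let $C$ be the centralizer of $\nu$ in the normalizer of $N$. Its Lie algebra
contains $\fs_0$, so $NCP$ is dense in $G$ by \eqref{eqn:degenerate}. Hence
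$\phi(cm) \neq 0$ for some geometric points $c \in C$ and $m \in M$. Both commute
with $\nu$, so
\[
  t^{-i}\phi(cm) = \phi(\nu(t)cm) = \phi(cm\nu(t))
  = t^{\langle \mu, \nu \rangle}\phi(cm).
\]
This proves the claim.

Let $\Phi$ be an invariant polynomial as in the statement. We may assume that it has
bidegree $(d,e)$ with $d > 0$. Then
$\Phi(v_0, \cdot) \in \operatorname{Sym}^e \fg$ is $N$-invariant, of $\nu$-weight
$dj \neq 0$. Let $D \in U(\fg)$ be its symmetrization, acting on $F[G]$ through left
translation. It maps $R_i$ to $R_{i+dj}$ and commutes with right translations. By
\eqref{eqn:weights}, it kills all right $U$-invariants in $R$. These generate $R$
under right translations, so $DR = 0$.

For $\phi \in R$ with $\phi(1) = 0$, we obtain
$0 = D(\phi^e)(1) = \pm e!\, \Phi(v_0, d\phi_1)$. Now apply
\eqref{eqn:differentials}.
\end{proof}

\section{Analytic background}\label{sec:analytic}

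Embed $G$ in a general linear group. Let $\fL \subset \fg$ be the lattice of integral
matrices and $\fL^\vee \subset \fg^\vee$ its dual lattice. Let $\fg_m$ be the set of
$\zeta \in \fg$ whose eigenvalues have absolute value at most $|\varpi|^m$. It is
open and $G(F)$-stable, and it contains $\varpi^m \fL$.

We always take $m$ so large that the exponential series converges on $\fg_m$. Then
$\exp$ is continuous and equivariant, and it maps $\fh \cap \fg_m$ into $H(F)$ for
every algebraic subgroup $H$. For large $n$, the set $K_n := \exp(\varpi^n \fL)$ is
the principal congruence subgroup of level $n$.

\subsection{Lowering the level}

The argument below goes back to Howe's work on germs of characters \cite{Ho}.
Relative versions appear in \cite{RR,AGS}. The principle that $H$-invariant forms
only see $\fh^\perp$ is also central in \cite{NV}.

\begin{lemma}\label{lem:level}
Let $\pi$ be irreducible and smooth, let $\Gamma \subset G(F)$ be finite, and let
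$\Omega$ be a neighborhood in $\fL^\vee$ of its nilpotent elements. There exist
$c \geq 1$ and $n_0$ such that the following holds for $n \geq n_0$.

The space $\pi^{K_n}$ is the direct sum of at most $q^{c \dim \fg}$ eigenspaces of
$K_{n-c}$. Let $u \neq 0$ lie in one of them, and suppose that $u$ is fixed by
$\exp(\fs \cap \varpi^{n-c}\fL)$ for a subspace $\fs \subset \fg$. Then there is
$\theta \in \Omega \cap \fs^\perp$ such that
\[
  \gamma \in \Gamma, \quad \gamma\theta \in \varpi \fL^\vee
  \quad \Longrightarrow \quad \pi(\gamma)u \in \pi^{K_{n-1}} .
\]
\end{lemma}
\begin{proof}
Choose homogeneous generators $I_j$ of positive degree of $F[\fg^\vee]^G$, with
integral coefficients relative to $\fL^\vee$. By compactness, for large $c$ we have
\begin{equation}\label{eqn:c}
  \{ \theta \in \fL^\vee : I_j(\theta) \in \varpi^c\fo \text{ for all } j \}
  \subset \Omega, \qquad
  \gamma^{-1}\fL \subset \varpi^{1-c}\fL \quad (\gamma \in \Gamma).
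\end{equation}
Fix such a $c$, and fix $m$ with $\pi^{K_m} \neq 0$. For large $n \geq m + c$, the
logarithm identifies $K_{n-c}/K_n$ with the abelian group
$\varpi^{n-c}\fL/\varpi^n\fL$. This gives the decomposition.

The eigencharacter of $u$ is
$\exp\zeta \mapsto \psi(\varpi^{-n}\langle\theta,\zeta\rangle)$, where
$\theta \in \fL^\vee$ is determined modulo $\varpi^c\fL^\vee$. Our assumption says
that $\theta(\fs \cap \fL) \subset \varpi^c\fo$. Since $\fs \cap \fL$ is a direct
summand of $\fL$, we may take $\theta \in \fs^\perp$.

The translates of $\pi^{K_m}$ span $\pi$. So some $gK_mg^{-1}$-fixed vector has
nonzero projection to the eigenspace of $u$. The eigencharacter is therefore trivial
on $\exp(\varpi^{n-c}\fL \cap \varpi^m g\fL)$. Taking dual lattices, we get
\[
  \theta = \theta_1 + g\theta_2, \qquad
  \theta_1 \in \varpi^c\fL^\vee, \quad \theta_2 \in \varpi^{n-m}\fL^\vee .
\]
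Hence $I_j(\theta) \equiv I_j(\theta - \theta_1) = I_j(\theta_2) \equiv 0$ modulo
$\varpi^c$, and $\theta \in \Omega$.

Finally, let $\gamma \in \Gamma$ and $\zeta \in \varpi^{n-1}\fL$. By \eqref{eqn:c},
$\exp\zeta$ acts on $\pi(\gamma)u$ by
$\psi(\varpi^{-n}\langle\gamma\theta,\zeta\rangle)$. This scalar is $1$ if
$\gamma\theta \in \varpi\fL^\vee$.
\end{proof}

\subsection{Finite-dimensional representations}

\begin{lemma}\label{lem:eta}
Let $H \subset G$ be connected, and let $\eta$ be an irreducible finite-dimensional
smooth representation of $H(F)$. There exist $m$ and a linear form $\beta$ on $\fh$,
vanishing on $[\fh,\fh]$, such that $\eta(\exp\zeta)$ is the scalar
$\psi(\beta(\zeta))$ for all $\zeta \in \fh \cap \fg_m$.
\end{lemma}
\begin{proof}
Take a Levi decomposition $H = H_r \ltimes H_u$. The group $H_u(F)$ is divisible and
nilpotent, so the Zariski closure of its image is connected and solvable. By the
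Lie--Kolchin theorem it has an eigenvector. The eigencharacter has the form
$\exp\zeta \mapsto \psi(\beta(\zeta))$, where $\beta$ is a linear form on
$\fh_u/[\fh_u,\fh_u]$.

The finitely many eigencharacters are permuted by $H(F)$, which is Zariski dense in
the connected group $H$. So $H$ fixes $\beta$, and $H_u(F)$ acts by scalars. Extend
$\beta$ by zero on $\fh_r$; it is then the differential of a homomorphism
$b: H \to \mathbb{G}_{\mathrm a}$. The projection $\fh \to \fh_r$ preserves
eigenvalues. After twisting by $(\psi \circ b)^{-1}$, we may thus assume that $H$ is
reductive and $\beta = 0$.

The kernel of $\eta$ is open and normal. Let $\zeta \in \fh \cap \fg_m$. Its
nilpotent part has arbitrarily small $H(F)$-conjugates. By (BS), its semisimple part
is conjugate into the Lie algebra of one of finitely many maximal tori, where it is
as small as we wish if $m$ is large. So the exponentials of both parts lie in the
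kernel.
\end{proof}

\section{Finiteness of multiplicities}\label{sec:finite}

\subsection{Supercuspidal representations}

In this subsection $G$ is semisimple, and $\sigma$ is an irreducible supercuspidal
representation of $G(F)$.

\begin{proposition}\label{prop:vanishing}
Let $(\fs,\nu)$ satisfy \eqref{eqn:degenerate}, and define $\fn$ as in
\S\ref{sec:invariants}. For every large $m$, the space of $\sigma$ is spanned by the
vectors $\sigma(\exp\zeta)u - u$ with $\zeta \in \fn \cap \fg_m$ and $u \in \sigma$.
\end{proposition}
\begin{proof}
Let $N'$ be the subgroup generated by $\exp(\fn \cap \fg_m)$. It is open in $N(F)$,
hence closed and unimodular. Suppose that the $N'$-coinvariants of $\sigma$ are
nonzero.

Matrix coefficients embed $\sigma$ as a direct summand of $C^\infty_c(G(F))$. The
$N'$-coinvariants of the latter space are computed by integration over $N'$. Hence,
for some $\check{u} \in \check{\sigma}$, the $N'$-invariant form
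\[
  \ell(u) := \int_{N'} \langle \check{u}, \sigma(x^{-1})u \rangle \, dx
\]
is nonzero. Put $\ell_g := \ell \circ \sigma(g^{-1})$ and
$\Sigma_n := \{ g \in G(F) : \ell_g(\sigma^{K_n}) \neq 0 \}$. The space
$\sigma^{K_n}$ is finite-dimensional and the matrix coefficients have compact
support, so $\Sigma_n$ has bounded image in $G(F)/N'$.

Take $V$ and $v_0$ from Proposition \ref{prop:vector}, and give $V$ the maximum norm
relative to a basis. Since $N'$ fixes $v_0$, the function $g \mapsto \|gv_0\|$ takes
finitely many values on $\Sigma_n$. We will show that for large $n$ it has no
minimum there.

Let $\mathcal{Z}$ be the compact set of pairs $(v,\theta) \in V \times \fL^\vee$,
with $\|v\| = 1$, at which all the polynomials of Proposition \ref{prop:vector}
vanish. If $(v,\theta) \in \mathcal{Z}$ and $\theta$ is nilpotent, then $(v,\theta)$
is unstable. By (K), some $\gamma \in G(F)$ then satisfies
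\begin{equation}\label{eqn:contract}
  \|\gamma v\| < 1, \qquad \gamma\theta \in \varpi\fL^\vee .
\end{equation}
These conditions are open in $(v,\theta)$. By compactness, there are a finite set
$\Gamma$ and a neighborhood $\Omega$ of the nilpotent elements of $\fL^\vee$ such
that every $(v,\theta) \in \mathcal{Z}$ with $\theta \in \Omega$ satisfies
\eqref{eqn:contract} for some $\gamma \in \Gamma$.

Apply Lemma \ref{lem:level} to $\sigma$, $\Gamma$ and $\Omega$. Take $n \geq n_0$
with $n - c \geq m$ and $\Sigma_n \neq \varnothing$. Given $g \in \Sigma_n$, choose
a $K_{n-c}$-eigenvector $u \in \sigma^{K_n}$ with $\ell_g(u) \neq 0$. The form
$\ell_g$ is invariant under $\exp(g\fn \cap \varpi^{n-c}\fL)$, so this set fixes
$u$. Let $\theta \in \Omega \cap (g\fn)^\perp$ be given by the lemma, and let $v$ be
a multiple of $gv_0$ of norm $1$.

The equations defining $\mathcal{Z}$ are $G$-invariant and can be taken
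bihomogeneous. So Proposition \ref{prop:vector} gives $(v,\theta) \in \mathcal{Z}$.
Choose $\gamma \in \Gamma$ satisfying \eqref{eqn:contract}. Then
\[
  \sigma(\gamma)u \in \sigma^{K_{n-1}} \subset \sigma^{K_n}, \qquad
  \ell_{\gamma g}(\sigma(\gamma)u) = \ell_g(u) \neq 0 .
\]
Thus $\gamma g \in \Sigma_n$ and $\|\gamma g v_0\| < \|g v_0\|$. This is the desired
contradiction.
\end{proof}

\begin{theorem}\label{thm:cuspidal}
Let $H$ be connected and $F$-spherical, and let $\eta$ be as in Lemma
\ref{lem:eta}. For every $u_0 \in \sigma$ there is a compact set $C \subset G(F)$
such that
\[
  \ell(\sigma(g)u_0) = 0 \qquad
  \text{for all } \ell \in \Hom_{H(F)}(\sigma,\eta) \text{ and } g \notin H(F)C .
\]
Consequently, $\Hom_{H(F)}(\sigma,\eta)$ is finite-dimensional.
\end{theorem}
\begin{proof}
The second assertion follows from the first. Indeed, if $u_0 \neq 0$, then $\ell$ is
determined by its restriction to the finite-dimensional span of $\sigma(C)u_0$.

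Suppose that $\ell_n(\sigma(g_n)u_0) \neq 0$, where $g_n$ tends to infinity modulo
$H(F)$. Apply Proposition \ref{prop:limit}. After conjugating $(H,\eta)$, we may
assume $w = 1$. For large $n$ the vector $u := \sigma(c_n)u_0$ is independent of
$n$, and $\ell'_n := \ell_n \circ \sigma(a_n)$ satisfies $\ell'_n(u) \neq 0$. Take
$m$ and $\beta$ from Lemma \ref{lem:eta}, and define
$\beta_n(\zeta) := \beta(a_n\zeta)$ on $\fh_n$. Then
\begin{equation}\label{eqn:equivariance}
  \ell'_n \circ \sigma(\exp\zeta) = \psi(\beta_n(\zeta))\,\ell'_n, \qquad
  \zeta \in \fh_n \cap \fg_m .
\end{equation}

The forms $\beta_n$ are uniformly bounded on $\fh_n \cap \fL$. Otherwise, along a
subsequence, there would be $\zeta_n \in \fh_n$ with $\zeta_n \to 0$ and
$\psi(\beta_n(\zeta_n)) \neq 1$. As $\exp\zeta_n$ eventually fixes $u$, this would
contradict \eqref{eqn:equivariance}. So we may assume that the graphs of $\beta_n$
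in $\fg \oplus F$ converge to the graph of a form $\beta_\infty$ on $\fh_\infty$.
This form vanishes on $[\fh_\infty,\fh_\infty]$.

Let $A$ act trivially on the summand $F$. Let $\sum_\chi e_\chi$ be the weight
decomposition of a Pl\"ucker vector of the graph of $\beta$. The graph of $\beta_n$
corresponds to $\sum_\chi \chi(a_n)^{-1}e_\chi$. Let $\Xi$ be the set of weights
occurring in the limit line. For $\chi,\chi' \in \Xi$, the sequence
$(\chi/\chi')(a_n)$ converges in $F^\times$. Let $A_\infty$ be the identity
component of the common kernel of these characters $\chi/\chi'$. Then $A_\infty$
preserves $\fh_\infty$ and $\beta_\infty$, and $(a_n)$ is bounded modulo
$A_\infty(F)$.

Since $(a_n)$ is unbounded modulo $H(F)$, we have $A_\infty \not\subset H$. As
$\fh_\infty \cap \fp = \fh \cap \fp$, there is a cocharacter $\nu$ of $A_\infty$
with $d\nu(1) \notin \fh_\infty$. Thus $(\fh_\infty,\nu)$ satisfies
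\eqref{eqn:degenerate}. The form $\beta_\infty$ vanishes on the nonzero weight
spaces of $\nu$ and on commutators, hence on $\fn$.

By Proposition \ref{prop:vanishing}, we can write $u$ as a finite sum
\[
  u = \sum_i \bigl( \sigma(\exp\zeta_i)u_i - u_i \bigr), \qquad
  \zeta_i \in \fn \cap \fg_m .
\]
Choose $\zeta_{i,n} \in \fh_n$ tending to $\zeta_i$. For large $n$ we have
\[
  \zeta_{i,n} \in \fg_m, \qquad \psi(\beta_n(\zeta_{i,n})) = 1, \qquad
  \sigma(\exp\zeta_{i,n})u_i = \sigma(\exp\zeta_i)u_i .
\]
Now \eqref{eqn:equivariance} gives $\ell'_n(u) = 0$, a contradiction.
\end{proof}

\subsection{The general case}

The remaining reductions are standard; compare \cite{De} and
\cite[Appendix B]{AGS}. The group $G$ is again reductive.

\begin{proof}[Proof of Theorem \ref{thm:A}]
(i)$\Rightarrow$(ii). We may assume that $\pi$ is irreducible. Suppose first that it
is supercuspidal, and let $Z$ be the connected center of $G$. Replace $\eta$ by the
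subspace on which $(H \cap Z)(F)$ acts by the central character of $\pi$. Extend it
to $H(F)Z(F)$ by that character, and induce to $(HZ)(F)$. The index is finite by
(BS), and the Hom space is unchanged. So we may assume $Z \subset H$.

The group $(H \cap G_{\mathrm{der}})^\circ$ is then $F$-spherical in
$G_{\mathrm{der}}$. The restriction of $\pi$ to $G_{\mathrm{der}}(F)$ is a finite
sum of irreducible supercuspidal representations. We conclude by applying Theorem
\ref{thm:cuspidal} to the composition factors of the restriction of $\eta$.

In general, $\pi$ is a quotient of $\operatorname{Ind}_Q^G\sigma$, where $\sigma$ is
an irreducible supercuspidal representation of the Levi quotient $L$ of a parabolic
subgroup $Q$. By (O), the restriction of $\operatorname{Ind}_Q^G\sigma$ to $H(F)$
has a finite filtration indexed by double cosets. After conjugating $(Q,\sigma)$, a
given graded piece is compactly induced from $\sigma|_{H_Q(F)}$, where
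$H_Q := H \cap Q$. Its space of maps to $\eta$ is
\[
  \Hom_{H_Q(F)}(\sigma, \eta \otimes \delta) = \Hom_{H_L(F)}(\sigma, \eta') .
\]
Here $\delta$ is a quotient of modular characters, $H_L$ is the image of $H_Q$ in
$L$, and $\eta'$ is the space of $(H \cap U_Q)(F)$-invariants of
$\eta \otimes \delta$. We have used that $H_Q(F) \to H_L(F)$ is onto, its kernel
being unipotent.

Let $P' \subset Q$ be a minimal parabolic subgroup. The set
$H_Q(F) \backslash Q(F) / P'(F)$ injects into the finite set
$H(F) \backslash G(F) / P'(F)$. So $H_L$ has an open orbit on $Q/P'$, that is, $H_L$
is $F$-spherical in $L$. The supercuspidal case now applies to each graded piece.

(ii)$\Rightarrow$(iii) is trivial.

(iii)$\Rightarrow$(i). Suppose that $H$ has no open orbit on $G/P$. By Rosenlicht's
theorem, there is a nonconstant $H$-invariant rational function $\phi$ on $G/P$. The
smooth densities on $(G/P)(F)$ form a representation of finite length. Choose
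infinitely many disjoint open subsets of $F$ with nonempty preimages under $\phi$.
Integration over these preimages gives linearly independent $H(F)$-invariant forms.
Hence (iii) fails for some irreducible subquotient.
\end{proof}

\section{Convergence of zeta integrals}\label{sec:conv}

In this section $X^+ = H \backslash G$ is affine and $F$-spherical. The stabilizers
are reductive by Matsushima's criterion, so $X^+(F)$ carries an invariant measure.
We use it to identify half-densities with functions.

\subsection{Growth of coefficients}

For absolutely spherical $H$, the next lemma follows from Knop's theory of the
moment map \cite{Kn90}.

\begin{lemma}\label{lem:null}
Every nilpotent $\theta \in \fh^\perp$ is unstable under $H^\circ$.
\end{lemma}
\begin{proof}
We may assume that $H$ is connected. Let $\mu: T^*(G/P) \to \fg^\vee$ be the moment
map, and put $\Lambda := \mu^{-1}(\fh^\perp)(F)$. By (K), $\theta$ annihilates a
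parabolic subalgebra defined over $F$, so $\theta \in \mu(\Lambda)$. By (O),
$\Lambda$ consists of the $F$-points of the conormal bundles to finitely many
$H$-orbits, each having an $F$-point. The irreducible components of its Zariski
closure $\overline{\Lambda}$ are therefore conic and Lagrangian.

Let $\Phi$ be a homogeneous $H$-invariant polynomial of positive degree on
$\fg^\vee$. The local analytic flow of the Hamiltonian vector field of
$\Phi \circ \mu$ preserves the moment map for $H$, hence preserves $\Lambda$. This
vector field is thus tangent to $\overline{\Lambda}$, and so to each of its
components. As these are Lagrangian, $\Phi \circ \mu$ is constant on each of them.
As they are conic, the constant is zero. Hence $\Phi(\theta) = 0$.
\end{proof}

Embed $X^+$ as a closed orbit in a module with a maximum norm $\|\cdot\|$. Put
$X^+_k := \{x \in X^+(F) : \|x\| \leq q^k\}$.

\begin{proposition}\label{prop:growth}
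Let $\pi$ be irreducible. There is a constant $C$ such that, for all
$\varphi \in \mathcal{N}_\pi$ and $v \in \pi$,
\[
  \operatorname{vol}(X^+_k) = O(C^k), \qquad
  \sup_{X^+_k} |\varphi(v)| = O(C^k) \qquad (k \to \infty).
\]
\end{proposition}
\begin{proof}
Embed $\pi$ in a representation induced from an essentially unitary supercuspidal
representation. The $L^2$-norm over a special maximal compact subgroup gives a norm
on $\pi$. Every $\pi(g)$ is bounded for this norm, and $K_n$ acts isometrically for
large $n$.

Let $\ell$ be an $H(F)$-invariant form on $\pi$, and let $b_n$ be the norm of its
restriction to $\pi^{K_n}$. By Lemma \ref{lem:null}, (K) and compactness, there are
a finite set $\Gamma \subset H(F)$ and a neighborhood $\Omega$ as in Lemma
\ref{lem:level} such that each $\theta \in \Omega \cap \fh^\perp$ satisfies
$\gamma\theta \in \varpi\fL^\vee$ for some $\gamma \in \Gamma$.

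Let $n$ be large and let $u \in \pi^{K_n}$ be a $K_{n-c}$-eigenvector with
$\ell(u) \neq 0$. By Lemma \ref{lem:level}, there is $\gamma \in \Gamma$ with
$\pi(\gamma)u \in \pi^{K_{n-1}}$. Since $\ell(u) = \ell(\pi(\gamma)u)$, we obtain
\begin{equation}\label{eqn:recursion}
  b_n \leq q^{c\dim\fg} \max_{\gamma \in \Gamma}\|\pi(\gamma)\| \cdot b_{n-1} .
\end{equation}
So $b_n$ grows at most exponentially, at a rate independent of $\ell$. The same
holds for the stabilizer of any point of $X^+(F)$.

Invariant polynomials are constant on $X^+$. Hence, as $\|x\| \to \infty$, the
multiples of $x$ of norm $1$ approach the compact set of unstable vectors of norm
$1$. By (K), there are $k_0$ and a finite set $\Gamma_1 \subset G(F)$, containing
$1$, such that each $x \notin X^+_{k_0}$ satisfies $\|x\gamma^{-1}\| < \|x\|$ for
some $\gamma \in \Gamma_1$. Fix a large $m$, and cover the compact set $X^+_{k_0}$
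by finitely many sets $x_iK_m$. Then
\[
  X^+_k \subset \bigcup_i x_i K_m \Gamma_1^k \qquad (k \geq k_0 \geq 0),
\]
where $\Gamma_1^k$ is the set of $k$-fold products. This proves the volume estimate.

For $g \in K_m\Gamma_1^k$, the vector $\pi(g)v$ has norm at most $C_1^k\|v\|$ and is
fixed by $K_{n(v)+C_2k}$, where $C_1$ and the integer $C_2$ do not depend on $v$.
Since $\varphi(v)(x_ig) = \varphi(\pi(g)v)(x_i)$, the second estimate follows from
\eqref{eqn:recursion} for the forms $\varphi(\cdot)(x_i)$.
\end{proof}

\subsection{Proof of convergence}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The coordinates of the closed embedding of $X^+$ belong to
$F[X][(f_1 \cdots f_r)^{-1}]$. So there is $d > 0$ such that
$\|x\| = O(|f_1 \cdots f_r(x)|^{-d})$ on $C \cap X^+(F)$, for every compact
$C \subset X(F)$. Each $|f_i|$ is bounded on $C$. If $\Re\lambda_i \geq \kappa \geq 0$
for all $i$, it follows that $|f|^\lambda$ is $O(\max(1,\|x\|)^{-\kappa/d})$ there.
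Proposition \ref{prop:growth} gives the result for large $\kappa$.
\end{proof}

\section{Prehomogeneous vector spaces}\label{sec:pvs}

From now on $X$ is as in Theorem \ref{thm:C}, $\pi$ is irreducible, and
$\Schw := \Schw(X)$. As in \cite{Sa} and \cite[\S6.3]{Li1}, the functional equation
will come from the fact that the boundary supports no equivariant family of
distributions. Theorem \ref{thm:A} takes the place of the hypotheses made there. It
is applied to subgroups that need not be reductive or wavefront.

\subsection{Boundary orbits}

\begin{proposition}\label{prop:boundary}
The group $G(F)$ has finitely many orbits on $X(F)$. Let $y \in \partial X(F)$ have
stabilizer $H$, and put $H^\flat := H \cap \bigcap_i \ker\omega_i$. Then $H^\flat$
is $F$-spherical. Moreover, there exist $h \in H(F)$ and an index $i$ such that
$|\omega_i(h)| < 1$ and $\omega_j(h) = 1$ for all $j \neq i$.
\end{proposition}
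\begin{proof}
Let $Y \subset X$ be an irreducible closed $G$-stable subvariety with $Y(F)$ Zariski
dense. Put $J := \{j : f_j|_Y = 0\}$. Let $\phi \in F(Y)^\times$ be a
$P$-eigenfunction whose character has the form $\prod_{j \in J}\omega_j^{n_j}$. We
claim that all $n_j$ vanish and that $\phi$ is constant.

The ideal of denominators of $\phi$ is nonzero and $P$-stable. By Lemma
\ref{lem:eigen} it contains a nonzero $P$-eigenfunction. So $\phi = \phi_1/\phi_2$
with $P$-eigenfunctions $\phi_1,\phi_2 \in F[Y]$. Lift them to $P$-eigenfunctions on
$X$ by a $G$-equivariant splitting of $F[X] \to F[Y]$. Since $P$ has an open orbit
on $X$, the lifts satisfy
\[
  \phi_1 = c\,\phi_2 \prod_{j \in J} f_j^{n_j}, \qquad c \in F^\times .
\]
For $j \in J$, the irreducible polynomial $f_j$ divides neither lift, because
neither vanishes on $Y$. Unique factorization proves the claim.

Taking all $n_j = 0$, we see from Rosenlicht's theorem that $P$ has an open orbit on
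$Y$. By noetherian induction, $X(F)$ meets finitely many $G$-orbits. With (BS), this
gives the first assertion.

Now take $Y := \overline{yG}$, so that $J \neq \varnothing$. After translating by
$G(F)$, we may assume that $y$ lies in the open $P$-orbit, so that
$\fh + \fp = \fg$. Every character of $P$ trivial on $H \cap P$ is the character of
a rational eigenfunction on $Y$. The claim therefore shows that
\[
  (\omega_j)_{j \in J}: H \cap P \to \Gm^J
\]
is surjective. For $j \notin J$ we have $f_j(y) \neq 0$, so $\omega_j|_H = 1$. It
follows that $\fh = \fh^\flat + (\fh \cap \fp)$, whence $\fh^\flat + \fp = \fg$.
Finally, the image of $(H \cap P)(F)$ has finite index in $(F^\times)^J$ by (BS).
This yields $h$.
\end{proof}

If $X$ is absolutely spherical, the same argument over $\bar{F}$ shows that
$H^\flat$ is absolutely spherical.

Let $\hat{\pi}$ denote $\pi \otimes \mathcal{O}$, with the action twisted by the
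$\mathcal{O}$-valued character $|\omega|^\lambda$. Groups in subscript denote
coinvariants.

\begin{proposition}\label{prop:torsion}
There are $t_i \in \CC[z_i]$ with $t_i(0) = 1$ such that $t := t_1 \cdots t_r$
annihilates the cokernel of
\[
  \bigl(\hat{\pi} \otimes C^\infty_c(X^+)\bigr)_{G(F)} \longrightarrow
  \bigl(\hat{\pi} \otimes \Schw\bigr)_{G(F)} .
\]
\end{proposition}
\begin{proof}
The quotient $\Schw/C^\infty_c(X^+)$ has a finite filtration indexed by the
$G(F)$-orbits in $\partial X(F)$. Since coinvariants are right exact, it suffices to
find such an annihilator for each graded piece. An orbit with stabilizer $H$
contributes $(\hat{\pi} \otimes \delta)_{H(F)}$, for a character $\delta$ of $H(F)$
that does not depend on $\lambda$.

As $|\omega|^\lambda$ is trivial on $H^\flat(F)$, this module equals
\[
  (W \otimes \mathcal{O})_{H(F)}, \qquad W := (\pi \otimes \delta)_{H^\flat(F)} .
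\]
By Theorem \ref{thm:A} and Proposition \ref{prop:boundary}, $W$ is
finite-dimensional. The element $h$ of that proposition acts on
$W \otimes \mathcal{O}$ as $z_i^e\, h|_W$, for some $e > 0$. Hence
$\det(1 - z_i^e\, h|_W)$ annihilates the coinvariants.
\end{proof}

\subsection{Local functional equation}

For $\xi \in \Schw$ and $n \in \Z^r$, let $\xi_n$ be the product of $\xi$ with the
characteristic function of $\{x : |f_i(x)| = q^{-n_i} \text{ for all } i\}$. Then
$\xi_n \in C^\infty_c(X^+)$, and the $n_i$ with $\xi_n \neq 0$ are bounded below. In
the range of Theorem \ref{thm:B},
\begin{equation}\label{eqn:series}
  Z_{\lambda,\varphi}(v \otimes \xi) = \sum_n z^n \int_{X^+(F)} \varphi(v)\,\xi_n .
\end{equation}
The sum is finite if $\xi \in C^\infty_c(X^+)$.

\begin{proof}[Proof of Theorem \ref{thm:C}]
(i) The zeta integral defines an $\mathcal{O}$-linear map from
$(\hat{\pi} \otimes \Schw)_{G(F)}$ to the functions on the range of convergence. By
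\eqref{eqn:series}, it maps $\hat{\pi} \otimes C^\infty_c(X^+)$ into $\mathcal{O}$.
Now apply Proposition \ref{prop:torsion}.

(ii) By Proposition \ref{prop:torsion}, an element $B \in \mathcal{L}_\pi$ is
determined by its restriction to $\pi \times C^\infty_c(X^+)$. This restriction is
in turn determined by
\[
  B'(v,\xi) := \sum_n z^{-n} B(v,\xi_n), \qquad \xi \in C^\infty_c(X^+).
\]
The form $B'$ is $G(F)$-invariant. The dual of
$(\pi \otimes C^\infty_c(X^+))_{G(F)}$ is $\mathcal{N}_\pi$, which is
finite-dimensional by Theorem \ref{thm:A} and (BS). Thus $B \mapsto B'$ is an
injective $\mathcal{K}$-linear map
$\mathcal{L}_\pi \to \mathcal{N}_\pi \otimes \mathcal{K}$. By (i) and
\eqref{eqn:series}, $Z_{\lambda,\varphi}$ belongs to $\mathcal{L}_\pi$ and is sent
to $\varphi \otimes 1$. This proves (ii).

(iii) Assertions (i) and (ii) also apply to $\check{X}$, with $\lambda$ replaced by
$-\lambda$. Composition with $\mathcal{F}$ is an isomorphism from the corresponding
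space $\check{\mathcal{L}}_\pi$ onto $\mathcal{L}_\pi$. The functional equation says
exactly that $\gamma(\pi)$ is the composite of the isomorphisms
\[
  \check{\mathcal{N}}_\pi \otimes \mathcal{K} \longrightarrow
  \check{\mathcal{L}}_\pi \longrightarrow \mathcal{L}_\pi \longrightarrow
  \mathcal{N}_\pi \otimes \mathcal{K} . \qedhere
\]
\end{proof}

\subsection{Connection with $L^2$ theory}

We recall the setting of \cite[\S4.6]{Li1}. Write the Plancherel decomposition as
\[
  L^2(X^+) = \int^\oplus \tau \otimes \mathcal{M}_\tau \, d\mu(\tau).
\]
Its restriction to $\Schw$ is given by equivariant maps
$\alpha_\tau: \Schw \to \tau \otimes \mathcal{M}_\tau$. Put
$\pi := \check{\tau}^\infty$. For almost all $\tau$, the space
$\mathcal{M}_\tau^\vee$ embeds in $\mathcal{N}_\pi$ by the rule
\begin{equation}\label{eqn:pairing}
  \int_{X^+(F)} \varphi(v)\,\xi
  = \langle v \otimes \varphi, \alpha_\tau(\xi) \rangle,
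  \qquad \xi \in C^\infty_c(X^+).
\end{equation}
The following statement is assumed as a hypothesis in \emph{loc.\ cit.}

\begin{theorem}\label{thm:L2}
For $\mu$-almost all $\tau$, the following holds. For all
$\varphi \in \mathcal{M}_\tau^\vee$, $v \in \pi$ and $\xi \in \Schw$, the rational
function $Z_{\lambda,\varphi}(v \otimes \xi)$ is regular wherever
$\Re\lambda_i \geq 0$ for all $i$. Its value at $\lambda = 0$ is
$\langle v \otimes \varphi, \alpha_\tau(\xi) \rangle$.
\end{theorem}
\begin{proof}
Since $\Schw$ has countable dimension, we may fix $\xi$. For small $\epsilon > 0$,
the function $|f_1 \cdots f_r|^{-2\epsilon}$ is locally integrable on $X(F)$. Writing
$|n| := \sum_i n_i$, we get
\[
  \int \sum_n q^{2\epsilon|n|}\,\|\alpha_\tau(\xi_n)\|^2 \, d\mu(\tau)
  = \sum_n q^{2\epsilon|n|}\,\|\xi_n\|_{L^2}^2 < \infty .
\]
So the inner sum is finite for almost all $\tau$. For such $\tau$, the
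Cauchy--Schwarz inequality shows that $\sum_n z^n \alpha_\tau(\xi_n)$ converges
absolutely and locally uniformly on $0 < |z_i| < q^\epsilon$.

We have $\sum_n \xi_n = \xi$ in $L^2$, so a subsequence of the partial sums converges
for almost all $\tau$. The value of the series at $z = (1,\ldots,1)$ is therefore
$\alpha_\tau(\xi)$, almost everywhere. The theorem now follows from
\eqref{eqn:series} and \eqref{eqn:pairing}.
\end{proof}

By Theorems \ref{thm:C} and \ref{thm:L2}, applied to $X$ and $\check{X}$, both
premises of \cite[\S4.6]{Li1} hold. Its conclusion is thus unconditional for these
spaces. Namely, for almost all $\tau$, the restriction of $\gamma(\pi)$ to
$\check{\mathcal{M}}_\tau^\vee$ can be evaluated at $\lambda = 0$. Its value is the
transpose of the isometry $\mathcal{M}_\tau \to \check{\mathcal{M}}_\tau$ induced by
the Fourier transform.

\end{document}
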